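# The Makeenko–Migdal equation and scrambling in the Sachdev–Ye–Kitaev model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the scramblon formula, predicted in the physics literature, for the out-of-time-order correlator of the Sachdev–Ye–Kitaev model with $N$ fermions and $p$-body interactions. The result holds almost surely at every fixed inverse temperature $\beta>0$, for $N^{1/3}(\log N)^4\le p=o(N^{1/2})$. It describes the whole nonlinear decay of the correlator, determines the scrambling time up to an error $o(1)$, and gives the limiting distribution of operator size. The main tool is a Makeenko–Migdal equation for two crossing chords, modeled on the local form of that equation in two-dimensional Yang–Mills theory.

## 1 Introduction

The Sachdev–Ye–Kitaev (SYK) model [SY, Kit] is the basic example of a quantum system that is expected to scramble in a time logarithmic in its size [SS]. Let $N$ and $p$ be even, and let $\psi_1,\dots,\psi_N$ be self-adjoint matrices of size $2^{N/2}$ with $\psi_i\psi_j+\psi_j\psi_i=2\delta_{ij}$. For $I=\{i_1<\dots<i_k\}$, put $\psi_I=i^{k(k-1)/2}\psi_{i_1}\cdots\psi_{i_k}$. These self-adjoint unitaries are orthonormal for the normalized trace $\mathrm{tr}$. The Hamiltonian is
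$$H=\frac1{\sqrt{\lambda M}}\sum_{|I|=p}J_I\psi_I,\qquad \lambda=\frac{2p^2}{N},\qquad M=\binom Np,$$
where the $J_I$ are independent standard Gaussians.

Scrambling is measured by out-of-time-order correlators. Fix $\beta>0$ and let
$$\mathcal T=\{\tau\in\mathbb C^4:\ \operatorname{Re}\tau_j>0,\ \tau_1+\tau_2+\tau_3+\tau_4=\beta\}.$$
For disjoint sets $U,V\subset\{1,\dots,N\}$, put $A=\psi_U$, $B=\psi_V$, and
$$F_N(\tau)=(-1)^{|U||V|}\,\frac{\mathrm{tr}\big(Ae^{-\tau_1H}Be^{-\tau_2H}Ae^{-\tau_3H}Be^{-\tau_4H}\big)}{\mathrm{tr}\,e^{-\beta H}}.\tag{1.1}$$
Replacing $A$ by $A(t)=e^{itH}Ae^{-itH}$ amounts to replacing $\tau$ by $\tau+it\eta$, where $\eta=(1,-1,1,-1)$. The usual choice of $\tau$ is the symmetric point $\tau^\circ=\frac\beta4(1,1,1,1)$.

Maldacena and Stanford [MS] found that for large $p$ the correlator first departs from its initial value at an explicit exponential rate $\kappa$. This describes only a small perturbation. The decay itself is predicted by the *scramblon formula*. It was derived at low temperature by Maldacena, Stanford, and Yang [MSY], and its general form was conjectured by Stanford, Yang, and Yao [SYY]. Gu, Kitaev, and Zhang [GKZ] obtained it at all temperatures, in closed form for large $p$, by selecting a class of diagrams and resumming their divergent series. The purpose of this paper is to prove the formula.

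Let $u_*\in(0,\pi/2)$ solve $2u_*=\beta\cos u_*$, and put
$$\kappa=2\cos u_*,\qquad t_*=\kappa^{-1}\log(4\kappa/\lambda).$$
(In the notation of [MS], $u_*=\pi v/2$ and $\kappa=2\pi v/\beta$.) For $\tau\in\mathcal T$, let
$$\varphi_1=\tfrac\kappa2(\tau_1+\tau_2)-u_*,\qquad \varphi_2=\tfrac\kappa2(\tau_2+\tau_3)-u_*,\qquad \varphi_3=\tfrac\kappa2(\tau_1+\tau_3)-u_*,$$
$$G_A=\frac{\cos u_*}{\cos\varphi_1},\qquad G_B=\frac{\cos u_*}{\cos\varphi_2},\qquad \zeta=\frac{e^{-i\varphi_3}}{\cos\varphi_1\cos\varphi_2}.$$
The cosines have positive real part, so $G_A$, $G_B$, and $\zeta$ have holomorphic logarithms on $\mathcal T$. We take these to be real at $\tau^\circ$, where $G_A=G_B=\kappa/2$ and $\zeta=1$. For $\alpha,\gamma,z>0$, define
$$\Phi_{\alpha,\gamma}(z)=\frac1{\Gamma(\gamma)}\int_0^\infty\frac{\xi^{\gamma-1}e^{-\xi}}{(1+z\xi)^{\alpha}}\,d\xi=z^{-\gamma}\,\mathsf U(\gamma,1+\gamma-\alpha,1/z).$$
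Here $\mathsf U$ is Tricomi's confluent hypergeometric function, so $\Phi_{\alpha,\gamma}$ extends to an entire function of $\log z$. For $\alpha,\gamma\ge0$, let
$$\Psi_{\alpha,\gamma}(z)=z\int_0^1\Phi_{\alpha+1,\gamma+1}(rz)\,dr.$$

**Theorem 1.1 (Scramblon formula).** *Suppose that $N\to\infty$ with $p\ge N^{1/3}(\log N)^4$ and $\lambda\to0$. Let $U$ and $V$ be deterministic, nonempty, and disjoint, with*
$$\alpha_N:=2|U|/p\to\alpha,\qquad\gamma_N:=2|V|/p\to\gamma,\qquad\alpha,\gamma\in[0,\infty).$$
*Fix $\tau\in\mathcal T$ and $R>0$, and write $z=\zeta e^{\kappa(t-t_*)}$. Then, almost surely, $F_N(\tau)\to G_A^\alpha G_B^\gamma$ and, uniformly for $0\le t\le t_*+R$,*
$$\frac{F_N(\tau)-F_N(\tau+it\eta)}{\alpha_N\gamma_N}=G_A^\alpha G_B^\gamma\,\Psi_{\alpha,\gamma}(z)+o(1).\tag{1.2}$$
*If $\alpha,\gamma>0$, then in the same sense*
$$F_N(\tau+it\eta)=G_A^\alpha G_B^\gamma\,\Phi_{\alpha,\gamma}(z)+o(1).\tag{1.3}$$

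Formula (1.2) includes single fermions. For $A=\psi_1$ and $B=\psi_2$ it gives
$$p^2\big(F_N(\tau^\circ)-F_N(\tau^\circ+i(t_*+s)\eta)\big)\longrightarrow4\int_0^\infty e^{-\xi}\log(1+e^{\kappa s}\xi)\,\frac{d\xi}\xi .$$
The theorem also has the following consequences.

**Corollary 1.2 (Scrambling time).** *Suppose $\alpha,\gamma>0$ and $0<\delta<1$, and define $z_\delta>0$ by $\Phi_{\alpha,\gamma}(z_\delta)=\delta$. Almost surely, the first time $t\ge0$ at which $F_N(\tau^\circ+it\eta)\le\delta F_N(\tau^\circ)$ is*
$$\kappa^{-1}\log\big(2\kappa z_\delta N/p^2\big)+o(1).$$

**Corollary 1.3 (Operator size).** *Suppose $\alpha>0$. Let $\rho=e^{-\beta H}/\mathrm{tr}\,e^{-\beta H}$, and expand $\rho^{1/4}A(t_*+s)\rho^{1/4}=\sum_Ic_I\psi_I$. Choose $I$ with probability proportional to $|c_I|^2$. Then the law of $p|I|/N$, given the couplings, converges weakly in probability to the law of*
$$\log\big(2(1+e^{\kappa s}Y)/\kappa\big),$$
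*where $Y$ has the gamma distribution with shape $\alpha$ and scale one.*

Earlier rigorous results on scrambling in this model are one-sided and concern fixed $p$. Lucas [Luc] proved a logarithmic lower bound on the scrambling time at infinite temperature, and Ma, Li, and Deng [MLD] proved one at every fixed temperature. The free energy has been determined in [GPSZ] at high temperature and in [He] at all temperatures. We know of no proof in the literature of the nonlinear formula (1.3) at any temperature. For the physics of operator size, see [QS, ZG].

Our theorem does not cover fixed $p$. The lower bound on $p$ enters only in Section 4, where we compare the model with a sum over chord diagrams at the cost of an error $N/p^3$ times a power of $\log N$.

The idea of the proof comes from Yang–Mills theory on the plane. There the Makeenko–Migdal equation [MM, Lévy] computes the alternating sum of the derivatives of a Wilson loop with respect to the four areas at a crossing. Driver, Hall, and Kemp [DHK] showed that this sum should be formed at the outset: after integration by parts the unwanted terms cancel locally, and no individual derivative has to be understood.

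In (1.1), the chord joining the two copies of $A$ crosses the chord joining the two copies of $B$. The $\tau_j$ play the role of the four areas, and *the time derivative is exactly the alternating sum*. Each derivative $\partial/\partial\tau_j$ has size $1/\lambda$, but the alternating sum carries a factor $\lambda$. It is expressed through the same correlator with $\alpha$ and $\gamma$ both raised by one (Theorem 2.4). As $\lambda\to0$, this becomes the hierarchy
$$\partial_zf_{\alpha,\gamma}=-\alpha\gamma f_{\alpha+1,\gamma+1}.$$
Its power series solution diverges, but a positivity property singles out $\Phi_{\alpha,\gamma}$.

The chord expansion is due to Erdős and Schröder [ES] and, for correlators, to Berkooz, Isachenkov, Narovlansky, and Torrents [BINT], who found an exact integral for the crossed correlator at fixed $\lambda$. Lin and Stanford [LS] explained the rate $\kappa$ by an algebra of chord operators, to which our equation is closely related. Positivity and Laplace transforms also appear, at a physical level of rigor, in [GKZ].

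## 2 A Makeenko–Migdal equation for chords

### 2.1 The set-up

Divide a circle into four consecutive arcs, and spread complex length $\tau_j$ uniformly over arc $j$. A *chord* is an unordered pair of points of the circle. Let $\nu$ be the complex measure on chords given by $\lambda^{-1}$ times the product of the length measures of the two endpoints. Its total variation satisfies
$$\|\nu\|\le\frac{T^2}{2\lambda},\qquad T:=1+\sum_j|\tau_j|.$$
The chord $A$ separates arcs $1,2$ from arcs $3,4$. The chord $B$ separates arcs $2,3$ from arcs $4,1$.

Suppose we are given a finite set of *colors*, a probability distribution on it, and a symmetric *crossing weight* $\chi$ on pairs of colors, with values in $[-1,1]$. For a finite family $\mathcal M$ of colored chords, called *marked*, define
$$\mathcal W(\mathcal M)=\sum_{n\ge0}\frac1{n!}\int\mathbb E\Big[\prod_{\text{crossing pairs}}\chi\Big]\,\nu(dc_1)\cdots\nu(dc_n).\tag{2.1}$$
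The *background* chords $c_1,\dots,c_n$ receive independent random colors. The product runs over all crossing pairs of chords, marked or not. The series converges absolutely.

**Lemma 2.1.** *For $\tau\in\mathcal T$, the number $\mathcal W(\emptyset)$ depends on $\tau$ only through $\beta$, and $|\mathcal W(\mathcal M)|\le\mathcal W(\emptyset)$.*

*Proof.* We use Speicher's random-sign model [Sp]. Give the indices $1,\dots,L$ independent random colors, and add one further index for each marked chord, with the color of that chord. Given the colors, choose independent signs $\epsilon_{ij}$, $i<j$, whose means are the crossing weights.

Let $Q_j$ be the tensor product of Pauli matrices with $\sigma_x$ in slot $j$, with $\sigma_z$ in each slot $i<j$ for which $\epsilon_{ij}=-1$, and with the identity elsewhere. The $Q_j$ are self-adjoint unitaries, and $Q_iQ_j=\epsilon_{ij}Q_jQ_i$. A product of them is traceless unless every index occurs an even number of times. Put $H_L=(\lambda L)^{-1/2}\sum_{j\le L}Q_j$.

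Go around the circle, writing the matrix of a marked chord at each of its endpoints and $e^{-\sigma H_L}$ for each intervening interval of complex length $\sigma$. Expand the exponentials in this product. In a term with $2n$ factors $H_L$, at most $(2n-1)!!\,L^n$ sequences of indices contribute to the trace, and all but $O(L^{n-1})$ of them use each of their indices exactly twice. For such a sequence, the expected trace is the expectation in (2.1). By dominated convergence, the expected trace of the product tends to $\mathcal W(\mathcal M)$ as $L\to\infty$.

The lengths $\sigma$ have nonnegative real parts and sum to $\beta$. Hölder's inequality for matrices therefore bounds the trace by $\mathrm{tr}\,e^{-\beta H_L}$, whose expectation tends to $\mathcal W(\emptyset)$. ∎

In the *chord model* there is a single background color. Two background chords cross with weight $q=e^{-\lambda}$. A background chord crosses $A$ with weight $a$ and $B$ with weight $b$, where $a,b\in(0,1]$. The crossing of $A$ with $B$ has weight one.

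We need this model with more general functions on the arcs. Define a four-linear form on polynomials by
$$\Lambda_{a,b}(x^{n_1},\dots,x^{n_4})=\sum_{\text{pairings}}(1-q)^{\#\text{chords}}\,q^{\#\text{crossings}}\,a^{n_A}b^{n_B}.$$
Here $n_j$ points lie on arc $j$, and $n_A$ and $n_B$ count the chords that cross $A$ and $B$. It is classical [ISV] that $\Lambda_{1,1}(h_1,\dots,h_4)=\int h_1h_2h_3h_4\,d\mu$, where $x=2\cos\theta$ and
$$d\mu=\frac1{2\pi}(q;q)_\infty\,|(e^{2i\theta};q)_\infty|^2\,d\theta,\qquad0\le\theta\le\pi.\tag{2.2}$$
As usual, $(y;q)_n=\prod_{0\le k<n}(1-yq^k)$.

Put $\hbar=\sqrt{\lambda(1-q)}$ and $g_\sigma(x)=e^{-\sigma x/\hbar}$, and write $g_\tau=(g_{\tau_1},\dots,g_{\tau_4})$. Then
$$\mathcal W(\{A,B\})=\Lambda_{a,b}(g_\tau),\qquad Z:=\mathcal W(\emptyset)=\int g_\beta\,d\mu .$$
The correlator of the chord model is
$$F_{\alpha,\gamma}(\tau)=Z^{-1}\Lambda_{q^{\alpha/2},\,q^{\gamma/2}}(g_\tau).$$
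It is holomorphic on $\mathcal T$ and bounded by one. Let $\mathcal R\subset\mathcal T$ be the set where $\tau_1=\bar\tau_2$ and $\tau_4=\bar\tau_3$. This set is invariant under $\tau\mapsto\tau+it\eta$.

**Lemma 2.2.** *(i) If $1\le p_j<\infty$ and $\sum_j1/p_j=1$, then*
$$|\Lambda_{a,b}(h_1,\dots,h_4)|\le\prod_j\|h_j\|_{L^{p_j}(\mu)}.$$
*In particular, $\Lambda_{a,b}$ extends continuously to continuous functions on $[-2,2]$.*

*(ii) If $\tau\in\mathcal R$, then $\gamma\mapsto F_{\alpha,\gamma}(\tau)$, $\gamma>0$, is the Laplace transform of a positive measure on $[0,\infty)$ of mass at most one.*

*Proof.* Use the matrices of Lemma 2.1, with the index of $B$ placed last, and put $x_L=\hbar H_L$. For polynomials $h_j$,
$$\Lambda_{a,b}(h_1,\dots,h_4)=\lim_{L\to\infty}\mathbb E\,\mathrm{tr}\big(Q_Ah_1(x_L)Q_Bh_2(x_L)Q_Ah_3(x_L)Q_Bh_4(x_L)\big).$$
The moments of $x_L$ converge to those of the compactly supported measure $\mu$. Hence $\mathbb E\,\mathrm{tr}|h_j(x_L)|^{p_j}\to\int|h_j|^{p_j}d\mu$, and Hölder's inequality gives (i).

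For (ii), let $O=e^{-\tau_2H_L}Q_Ae^{-\tau_3H_L}$. Since $\tau\in\mathcal R$, the relevant trace is $\mathrm{tr}(O^*Q_BOQ_B)$. Expand $O=\sum_{I\subset\{1,\dots,L\}}c_IQ_A\prod_{i\in I}Q_i$. The coefficients do not depend on the signs involving $B$. Averaging over those signs gives $\sum_I|c_I|^2b^{|I|}$, and $\sum_I|c_I|^2\le\mathrm{tr}\,e^{-\beta H_L}$. With $b=e^{-\lambda\gamma/2}$, this is a Laplace transform in $\gamma$. By Helly's theorem, the property passes to the limit. ∎

### 2.2 A generating function

Define the $q$-Hermite polynomials by $P_{-1}=0$, $P_0=1$, and $xP_n=P_{n+1}+(1-q^n)P_{n-1}$. Their generating function is
$$e_y(x)=\sum_{n\ge0}\frac{P_n(x)\,y^n}{(q;q)_n}=\frac1{(ye^{i\theta};q)_\infty(ye^{-i\theta};q)_\infty}.$$
For $a=b=1$, the next formula is the Askey–Wilson integral, and the proof is that of Ismail, Stanton, and Viennot [ISV]. We abbreviate $(y)=(y;q)_\infty$ and $\Pi=y_1y_2y_3y_4$.

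**Proposition 2.3.** *As formal power series in $y_1,\dots,y_4$,*
$$\Lambda_{a,b}(e_{y_1},\dots,e_{y_4})=\frac{(a^2b^2\Pi)}{(by_1y_2)(by_3y_4)(ay_2y_3)(ay_4y_1)(aby_1y_3)(aby_2y_4)}.\tag{2.3}$$

*Proof.* Read the points of one arc in order, keeping track of the number $k$ of open chords. A new point either opens a chord or closes one of the $k$ open chords. In the second case, the closed chord crosses the open chords that were opened after it, so the total weight is $(1-q)(1+q+\dots+q^{k-1})=1-q^k$. This is the recurrence for the $P_k$. It follows that $\Lambda_{a,b}(P_{n_1},\dots,P_{n_4})$ is the sum over pairings in which no chord has both ends on the same arc.

Let $n_{ij}$ be the number of chords between arcs $i$ and $j$. Crossings between chords that share exactly one arc give a $q$-multinomial coefficient for each arc. Crossings between chords that share both arcs give a $q$-factorial for each pair of arcs. The remaining crossings give $q^{n_{13}n_{24}}$. Including the factors $1-q$, the total weight for given $n_{ij}$ is
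$$\frac{\prod_i(q;q)_{n_i}}{\prod_{i<j}(q;q)_{n_{ij}}}\,q^{n_{13}n_{24}}\,b^{n_{12}+n_{34}}a^{n_{23}+n_{14}}(ab)^{n_{13}+n_{24}}.$$
We now sum over the $n_{ij}$, using two consequences of the $q$-binomial theorem:
$$\sum_n\frac{X^n}{(q;q)_n}=\frac1{(X)},\qquad\sum_{m,n}\frac{X^mY^nq^{mn}}{(q;q)_m(q;q)_n}=\frac{(XY)}{(X)(Y)}.\qquad∎$$

### 2.3 The equation

For an entire function $h$, put $h_\pm=h(2\cos(\theta\pm i\lambda/2))$ and
$$Dh=\frac{h_--h_+}{2i\sin\theta},\qquad Sh=h_++e^{i\theta}Dh.$$
Up to a constant, $D$ is the Askey–Wilson divided difference. With $y'=y/\sqrt q$, the product formula for $e_y$ gives $(e_y)_\pm=(1-y'e^{\pm i\theta})e_{y'}$. Therefore
$$Se_y=e_{y'},\qquad De_y=y'e_{y'}.\tag{2.4}$$
In particular, $S$ and $D$ preserve polynomials. A subscript $j$ will indicate that an operator acts on the $j$th argument of $\Lambda$, and $x_j$ denotes multiplication of that argument by $x$.

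**Theorem 2.4 (Makeenko–Migdal equation for chords).** *For any quadruple $h$ of entire functions,*
$$\Lambda_{a,b}\big((x_1-x_2+x_3-x_4)h\big)=\sqrt q\,(1-a)(1-b)\,\Lambda_{a\sqrt q,\,b\sqrt q}\big((D_1S_3+S_1D_3-D_2S_4-S_2D_4)h\big).\tag{2.5}$$
*In addition,*
$$\Lambda_{a,b}(h)=\Lambda_{a,\,b\sqrt q}\big((S_2S_3-aD_2D_3)h\big).\tag{2.6}$$

For $h=g_\tau$, the left-hand side of (2.5) is
$$-\hbar\left(\frac\partial{\partial\tau_1}-\frac\partial{\partial\tau_2}+\frac\partial{\partial\tau_3}-\frac\partial{\partial\tau_4}\right)\Lambda_{a,b}(g_\tau).$$

*Proof.* Since $D$ is a divided difference, $Dh$ and $Sh$ depend continuously on $h$, from locally uniform convergence on $\mathbb C$ to uniform convergence on $[-2,2]$. By Lemma 2.2(i), it suffices to treat polynomials. We may thus take $h=(e_{y_1},\dots,e_{y_4})$ and compare coefficients. Write $\Lambda$ for the expression (2.3).

Let $c_{ij}$ be the weight that a chord from arc $i$ to arc $j$ receives from $A$ and $B$. Thus $c_{ii}=1$, $c_{12}=c_{34}=b$, $c_{23}=c_{41}=a$, and $c_{13}=c_{24}=ab$. We have $xe_y=(y+y^{-1})e_y-y^{-1}e_{qy}$, and replacing $y_i$ by $qy_i$ multiplies $\Lambda$ by
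$$(1-a^2b^2\Pi)^{-1}\prod_{j\ne i}(1-c_{ij}y_iy_j).$$
Expanding this product gives, with indices taken modulo four,
$$\Lambda_{a,b}(x_ih)=\frac{\Lambda}{1-a^2b^2\Pi}\sum_{j=1}^4\Big(c_{ij}\,y_j-c_{i+2,j}\,\frac{ab\,\Pi}{y_j}\Big).\tag{2.7}$$
This is the integration by parts formula of the chord model, in which the point inserted on arc $i$ is joined to a point on arc $j$.

Now take the alternating sum over $i$. The cancellation is
$$\sum_i(-1)^{i-1}c_{ij}=(-1)^{j-1}(1-a)(1-b).$$
The left-hand side of (2.5) is therefore
$$\frac{(1-a)(1-b)\,\Lambda}{1-a^2b^2\Pi}\Big[(y_1+y_3)(1-aby_2y_4)-(y_2+y_4)(1-aby_1y_3)\Big].\tag{2.8}$$

Next, multiply $a,b$ by $\sqrt q$ and divide $y_1,y_3$ by $\sqrt q$ in (2.3). The only arguments that change are $aby_2y_4$ and $a^2b^2\Pi$, and both are multiplied by $q$. Hence
$$\Lambda_{a\sqrt q,\,b\sqrt q}(S_1S_3h)=\frac{1-aby_2y_4}{1-a^2b^2\Pi}\,\Lambda.$$
By (2.4), $\sqrt q\,(D_1S_3+S_1D_3)h=(y_1+y_3)S_1S_3h$. This accounts for the first term of (2.8). The second term is obtained in the same way from arcs $2$ and $4$.

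Finally, multiply $b$ by $\sqrt q$ and divide $y_2,y_3$ by $\sqrt q$. Only $ay_2y_3$ changes, so $\Lambda_{a,b\sqrt q}(S_2S_3h)=\Lambda/(1-ay_2y_3/q)$. Since $D_2D_3h=(y_2y_3/q)S_2S_3h$, we obtain (2.6). ∎

## 3 Solving the equation for small $\lambda$

In this section $\lambda\to0$ and $0\le t\le t_*+R$, so that $t=O(\log(1/\lambda))$. Constants may depend on $\tau$, on $R$, and on upper bounds for $\alpha$ and $\gamma$.

### 3.1 Concentration of the energy

On exponentials, the operators $S$ and $D$ act almost as scalars. Let $\omega_j=\frac\kappa2(\tau_j+it\eta_j)$ and
$$S_j^*=\frac{\cos(u_*-\omega_j)}{\cos u_*},\qquad D_j^*=-\frac{\sin\omega_j}{\cos u_*}.$$

**Lemma 3.1.** *Let $g=g_{\tau+it\eta}$. If $j\ne k$ and $X,Y\in\{S,D\}$, then, uniformly in $a,b\in(0,1]$,*
$$\Lambda_{a,b}(X_jY_kg)=X_j^*Y_k^*\,\Lambda_{a,b}(g)+O\big(\sqrt\lambda\,(1+t)^2e^{\kappa t}Z\big).$$

*Proof.* Put $u=\theta-\pi/2\in[-\pi/2,\pi/2]$, so that $x=-2\sin u$. By Jacobi's triple product identity and Poisson summation, the density (2.2) is proportional to
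$$\cos u\sum_{n\in\mathbb Z}(-1)^ne^{-2(u+n\pi)^2/\lambda}.$$
The sum is $O(e^{-2u^2/\lambda})$ on the whole interval, and it is $(1+o(1))e^{-2u^2/\lambda}$ near $u_*$. Also, $g_\beta=\exp(2\beta\sin u/\lambda+O(1))$.

The function $E(u)=-2u^2+2\beta\sin u$ has a critical point at $u_*$, and $E''\le-4$ on $[0,\pi/2]$. Thus $E(u)\le E(u_*)-2(u-u_*)^2$ for $u\ge0$, and in particular $E(u_*)\ge2u_*^2$. For $u<0$ we have $E(u)\le-2u^2$. In both cases, $E(u)\le E(u_*)-(u-u_*)^2$. Bounding $Z$ from below by integrating over $|u-u_*|\le\sqrt\lambda$, we find that the probability measure $\mu_\beta=Z^{-1}g_\beta\,\mu$ satisfies
$$d\mu_\beta\le C\lambda^{-1/2}e^{-(u-u_*)^2/\lambda}\,du.\tag{3.1}$$

Let $\varepsilon=2(\cosh(\lambda/2)-1)/\hbar=O(\lambda)$ and $c=2\sinh(\lambda/2)/\hbar=1+O(\lambda)$. Then $(g_\sigma)_\pm=g_\sigma\exp(\varepsilon\sigma\sin u\pm ic\sigma\cos u)$, and hence
$$\frac{Sg_\sigma}{g_\sigma}=e^{\varepsilon\sigma\sin u}\,\frac{\cos(u-c\sigma\cos u)}{\cos u},\qquad\frac{Dg_\sigma}{g_\sigma}=-e^{\varepsilon\sigma\sin u}\,\frac{\sin(c\sigma\cos u)}{\cos u}.$$
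Take $\sigma=\tau_j+it\eta_j$. At $(u,\varepsilon,c)=(u_*,0,1)$ these multipliers equal $S_j^*$ and $D_j^*$, which are $O(e^{\kappa t/2})$.

The singularities at $\cos u=0$ are removable, because
$$\frac{\sin(c\sigma\cos u)}{\cos u}=c\sigma\int_0^1\cos(rc\sigma\cos u)\,dr.$$
This formula also bounds the first derivatives of both multipliers in $(u,\varepsilon,c)$ by $C(1+t)^2e^{t\cos u}$. By the mean value theorem, each multiplier differs from its starred value by at most
$$C(1+t)^2(|u-u_*|+\lambda)\,e^{\kappa t/2+t|u-u_*|}.$$
Since $t\sqrt\lambda\to0$, (3.1) shows that this difference has norm $O(\sqrt\lambda(1+t)^2e^{\kappa t/2})$ in $L^r(\mu_\beta)$, for each fixed $r<\infty$.

Now apply Lemma 2.2(i) with $p_j=\beta/\operatorname{Re}\tau_j$. For any function $m$,
$$\|m\,g_{\tau_j+it\eta_j}\|_{L^{p_j}(\mu)}=Z^{1/p_j}\|m\|_{L^{p_j}(\mu_\beta)}.$$
Replacing the two multipliers by their starred values, one at a time, proves the lemma. ∎

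### 3.2 The initial condition

We will use Vitali's theorem twice, in the following form. Suppose a locally bounded sequence of holomorphic functions on $\mathcal T$ converges at all real points of $\mathcal T$, or at all points of $\mathcal R$. Then it converges on $\mathcal T$, and the limit is determined by its values on that subset. Indeed, $(\varphi_1,\varphi_2,\varphi_3)$ are affine coordinates on the convex set $\mathcal T$. In these coordinates the two subsets are open pieces of $\mathbb R^3$ and of $\mathbb R\times i\mathbb R\times i\mathbb R$, so both are sets of uniqueness.

**Lemma 3.2.** *If $\alpha_\lambda\to\alpha\ge0$ and $\gamma_\lambda\to\gamma\ge0$, then $F_{\alpha_\lambda,\gamma_\lambda}(\tau)\to G_A^\alpha G_B^\gamma$ for all $\tau\in\mathcal T$.*

*Proof.* By Vitali's theorem, we may assume that $\tau$ is real. All diagrams then have positive weight, so the diagrams with $a=b=1$ define a probability distribution. Under it, $F_{\alpha,\gamma}=\mathbb E[q^{\alpha n_A/2}q^{\gamma n_B/2}]$. At $t=0$, the addition formulas give
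$$S_2^*S_3^*-D_2^*D_3^*=\frac{\cos(u_*-\omega_2-\omega_3)}{\cos u_*}=\frac1{G_B}.$$
By (2.6) with $a=1$ and Lemma 3.1, $F_{0,\gamma+1}=G_BF_{0,\gamma}+O(\sqrt\lambda)$. Since $F_{0,0}=1$, the first two moments of $q^{n_B/2}$ tend to $G_B$ and $G_B^2$. Thus $q^{n_B/2}\to G_B$ in probability. Rotating the circle by one arc shows that $q^{n_A/2}\to G_A$ in probability. Bounded convergence completes the proof. ∎

### 3.3 The limiting hierarchy

We now apply Lemma 3.1 to the Makeenko–Migdal equation. We have
$$D_1^*S_3^*+S_1^*D_3^*=-\frac{\sin(\omega_1+\omega_3-u_*)+\sin u_*\cos(\omega_1-\omega_3)}{\cos^2u_*},$$
and similarly for arcs $2$ and $4$. The differences $\omega_1-\omega_3$ and $\omega_2-\omega_4$ do not depend on $t$. Since $\sum_j\omega_j=2u_*$,
$$\omega_1+\omega_3-u_*=-(\omega_2+\omega_4-u_*)=\varphi_3+i\kappa t.$$
The starred value of the operator on the right-hand side of (2.5) is therefore
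$$-\frac8{\kappa^2}\sin(\varphi_3+i\kappa t)+O(1)=-\frac{4i}{\kappa^2}\,e^{\kappa t-i\varphi_3}+O(1).$$

Differentiation in $t$ inserts $-(i/\hbar)(x_1-x_2+x_3-x_4)$. Moreover, $\sqrt q\,(1-a)(1-b)/\hbar=\frac14\lambda\alpha\gamma\,(1+O(\lambda))$. We conclude that
$$\partial_tF_{\alpha,\gamma}(\tau+it\eta)=-\alpha\gamma\Big[\frac\lambda{\kappa^2}e^{\kappa t-i\varphi_3}F_{\alpha+1,\gamma+1}(\tau+it\eta)+O\big(\lambda+\lambda^{3/2}(1+t)^2e^{\kappa t}\big)\Big].\tag{3.2}$$

Put $r=e^{\kappa(t-t_*)}=\lambda e^{\kappa t}/(4\kappa)$ and
$$f_{\alpha,\gamma}(r)=G_A^{-\alpha}G_B^{-\gamma}F_{\alpha,\gamma}(\tau+it\eta).$$
Extend $f_{\alpha,\gamma}$ as a constant to $0\le r\le\lambda/(4\kappa)$. By (3.2), it is Lipschitz on bounded intervals, uniformly in $\lambda$. Since $\zeta=4\kappa^{-2}G_AG_Be^{-i\varphi_3}$, integration of (3.2) gives
$$f_{\alpha,\gamma}(r)=f_{\alpha,\gamma}(0)-\alpha\gamma\Big[\zeta\int_0^rf_{\alpha+1,\gamma+1}(r')\,dr'+O\big(\sqrt\lambda\log^2\lambda\big)\Big].\tag{3.3}$$

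**Proposition 3.3.** *If $\alpha_\lambda\to\alpha>0$ and $\gamma_\lambda\to\gamma>0$, then $f_{\alpha_\lambda,\gamma_\lambda}(r)\to\Phi_{\alpha,\gamma}(\zeta r)$ for all $\tau\in\mathcal T$ and $r>0$.*

*Proof.* For fixed $r$, these functions of $\tau$ are holomorphic and locally bounded. By Vitali's theorem, we may assume that $\tau\in\mathcal R$. Then $G_A$, $G_B$, and $\zeta$ are positive.

For each integer $n\ge0$, consider $f_{\alpha_\lambda+n,\gamma}(r)$ as a function of $(\gamma,r)\in(0,\infty)\times[0,\infty)$. It is locally bounded and locally Lipschitz, uniformly in $\lambda$; for the variable $\gamma$ this follows from Lemma 2.2(ii). Pass to a subsequence along which all these functions converge locally uniformly, with limits $\phi_n(\gamma,r)$. By (3.3) and Lemma 3.2,
$$\phi_n(\gamma,r)=1-(\alpha+n)\gamma\zeta\int_0^r\phi_{n+1}(\gamma+1,r')\,dr'.\tag{3.4}$$

By Lemma 2.2(ii) and Helly's theorem, there are positive measures $m_{n,r}$ on $[G_B,\infty)$ such that
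$$\phi_n(\gamma,r)=\int y^{-\gamma}\,m_{n,r}(dy).$$
In particular, $\phi_n\ge0$. Then (3.4) gives $\phi_n\le1$, so each $m_{n,r}$ has mass at most one. These measures are vaguely continuous in $r$, by the continuity theorem for Laplace transforms. Hence
$$k_n(\xi,r):=\int e^{-\xi y}\,m_{n,r}(dy),\qquad\xi>0,$$
is continuous and lies between $0$ and $e^{-G_B\xi}$. Its Mellin transform is
$$\int_0^\infty\xi^{\gamma-1}k_n(\xi,r)\,d\xi=\Gamma(\gamma)\,\phi_n(\gamma,r).$$
Multiply (3.4) by $\Gamma(\gamma)$ and use $\gamma\Gamma(\gamma)=\Gamma(\gamma+1)$. Uniqueness of the Mellin transform gives
$$k_n(\xi,r)=e^{-\xi}-(\alpha+n)\zeta\xi\int_0^rk_{n+1}(\xi,r')\,dr'.$$

The factor $\gamma$, which was responsible for the divergence, has now disappeared. For fixed $\xi$,
$$\partial_r^nk_0=(-\zeta\xi)^n\,\alpha(\alpha+1)\cdots(\alpha+n-1)\,k_n,$$
and the right-hand side is bounded by $C^nn!$, uniformly in $r$. Thus $k_0(\xi,\cdot)$ is real analytic on $[0,\infty)$. Since $k_n(\xi,0)=e^{-\xi}$, its Taylor series at zero identifies it:
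$$k_0(\xi,r)=e^{-\xi}(1+\zeta r\xi)^{-\alpha}.$$
Taking the Mellin transform gives $\phi_0(\gamma,r)=\Phi_{\alpha,\gamma}(\zeta r)$. This limit does not depend on the subsequence. ∎

Now let $\alpha_\lambda\to\alpha\ge0$ and $\gamma_\lambda\to\gamma\ge0$, with $\alpha_\lambda\gamma_\lambda>0$. Apply Proposition 3.3 to the integrand in (3.3). By bounded convergence, uniformly for $0\le t\le t_*+R$,
$$\frac{F_{\alpha_\lambda,\gamma_\lambda}(\tau)-F_{\alpha_\lambda,\gamma_\lambda}(\tau+it\eta)}{\alpha_\lambda\gamma_\lambda}=G_A^\alpha G_B^\gamma\,\Psi_{\alpha,\gamma}(\zeta r)+o(1).\tag{3.5}$$
The same argument shows that the integrand defining $\Psi_{\alpha,\gamma}(\zeta r)$ is bounded. If $\alpha,\gamma>0$, passing to the limit in (3.3) also gives
$$\alpha\gamma\,\Psi_{\alpha,\gamma}(\zeta r)=1-\Phi_{\alpha,\gamma}(\zeta r).\tag{3.6}$$

## 4 Reduction to the chord model

It remains to compare the SYK model with the chord model. We interpolate between them and change one index of one chord at a time, in the manner of Lindeberg. Every error term is itself a chord sum, so Lemma 2.1 controls it even at complex times.

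Throughout this section, $\tau$ may be any point of $\mathcal T$ with $T=O(\log(1/\lambda))$. We set
$$\varepsilon_N=T^6N/p^3.$$
The assumptions of Theorem 1.1 imply that $T^4(\varepsilon_N+\lambda)\to0$. We use $p^2\le N$ without comment.

### 4.1 Replacing one index at a time

Take as colors the pairs $(I,m)$ with $I\subset\{1,\dots,N\}$ and $m\in\{0,\dots,p\}$. Define
$$\chi\big((I,m),(J,n)\big)=(-1)^{|I\cap J|}\exp\Big(-\frac2N\big(m|J|+n|I|+mn\big)\Big).$$
We call $(I,0)$ *sharp* and $(\emptyset,p)$ *diffuse*. For $0\le s\le1$, let a background chord be sharp with probability $s$, with a uniformly chosen $p$-element set, and diffuse otherwise. Write $\mathcal W_s$ for the sum (2.1), and put $Z_s=\mathcal W_s(\emptyset)$.

Give $A$ and $B$ the colors $(U,0)$ and $(V,0)$. We have $\psi_I\psi_J=(-1)^{|I||J|+|I\cap J|}\psi_J\psi_I$, and $p$ is even. Wick's formula therefore shows that $\mathcal W_1(\{A,B\})$ is the expectation of the signed numerator in (1.1), and that $Z_1=\mathbb E\,\mathrm{tr}\,e^{-\beta H}$. At the other end of the interpolation,
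$$Z_0=Z,\qquad\mathcal W_0(\{A,B\})=Z\,F_{\alpha_N,\gamma_N}(\tau).$$

We will repeatedly insert into (2.1) a product $\prod_K(1-\delta(K))$ over the chords $K$ of the diagram, where $\delta$ is bounded. Expand the product, and regard as marked those background chords that supply a factor $-\delta$. The result is
$$\sum_{\mathcal M'\subset\mathcal M}\sum_{m\ge0}\frac1{m!}\int\mathbb E\Big[\mathcal W_s(\mathcal M\cup\{K_1,\dots,K_m\})\prod_{K\in\mathcal M'\cup\{K_1,\dots,K_m\}}(-\delta(K))\Big]\,d\nu^{\otimes m}.\tag{4.1}$$
The rearrangement is justified by absolute convergence.

**Proposition 4.1.** *Let $\mathcal M$ consist of at most four sharp chords, whose sets have size $O(p)$. Let $\Omega$ be one plus the sum of the sizes of the pairwise intersections of these sets. Then*
$$Z_1=Z_0\,(1+O(\varepsilon_N)),\qquad|\mathcal W_1(\mathcal M)-\mathcal W_0(\mathcal M)|\le C\Omega\,\varepsilon_NZ_0.$$

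*Proof.* Let $I_j$ consist of the first $j$ terms of a uniformly random ordering of $\{1,\dots,N\}$. For a chord $c$, let $c_j$ denote $c$ with the color $(I_j,p-j)$. Thus $c_0$ is diffuse and $c_p$ is sharp. Differentiating (2.1) in $s$ gives
$$\partial_s\mathcal W_s(\mathcal M)=\sum_{j=0}^{p-1}\int\mathbb E\big[\mathcal W_s(\mathcal M\cup\{c_{j+1}\})-\mathcal W_s(\mathcal M\cup\{c_j\})\big]\,\nu(dc).\tag{4.2}$$

Fix $c$ and $j$, and write $I_{j+1}=I_j\cup\{\ell\}$. Let $c^-$ be $c$ with the color $(I_j,p-j-1)$. The two terms in brackets are obtained from $\mathcal W_s(\mathcal M\cup\{c^-\})$ by inserting $\prod_K(1-\delta_\ell(K))$ and $\prod_K(1-\bar\delta(K))$, respectively. The products run over the chords $K$ that cross $c$, and
$$\begin{aligned}&\delta_\ell(K)=2\cdot\mathbf 1_{\ell\in J},\quad\bar\delta(K)=1-e^{-2|J|/N}&&\text{if $K$ is sharp with set $J$,}\\&\delta_\ell(K)=\bar\delta(K)=1-e^{-2p/N}&&\text{if $K$ is diffuse.}\end{aligned}\tag{4.3}$$
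Expand both terms by (4.1). The chord sums that occur do not depend on $\ell$, and Lemma 2.1 bounds each of them by $Z_s$. The terms with no factor $\delta$ cancel.

Consider the terms with exactly one factor. We first average over $\ell$. For a sharp chord $K$,
$$|\mathbb E_\ell\,\delta_\ell(K)-\bar\delta(K)|=\Big|\frac{2|J\setminus I_j|}{N-j}-1+e^{-2|J|/N}\Big|\le C\Big(\frac{p^2}{N^2}+\frac{|J\cap I_j|}N\Big).$$
The average of the right-hand side over $I_j$ is $O(p^2/N^2)$. For a diffuse chord the difference is zero. These terms therefore contribute at most
$$C(1+\|\nu\|)\frac{p^2}{N^2}Z_s\le\frac{CT^2}NZ_s.$$

For the terms with at least two factors, we bound the two expansions separately. Given $\ell$, the background colors are independent, and each has $\mathbb E\,\delta_\ell(K)\le2p/N$. Put
$$\varrho=2\|\nu\|p/N\le T^2/p=o(1).$$
A single factor from $\mathcal M$ has mean $O(p/N)$, and a product of two or more such factors has mean $O(\Omega/N)$. The same bounds hold for $\bar\delta$. These terms thus contribute at most
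$$C\Big(\varrho^2+\frac pN\varrho+\frac\Omega N\Big)Z_s\le\frac{C\Omega T^4}{p^2}Z_s.$$

Summing over $j$ and integrating over $c$ in (4.2), we obtain
$$|\partial_s\mathcal W_s(\mathcal M)|\le C\Omega\,\|\nu\|\,\frac{T^4}p\,Z_s\le C\Omega\,\varepsilon_NZ_s.$$
The case $\mathcal M=\emptyset$ gives $Z_s=Z_0e^{O(\varepsilon_N)}$. Integration in $s$ now proves the second assertion. ∎

### 4.2 Short strings

When $\alpha\gamma=0$, we need an error that is small compared with $\alpha_N\gamma_N$. Write $\mathcal W_s(U,V)$ for $\mathcal W_s(\{A,B\})$, and let
$$\mathcal D_s=\mathcal W_s(U,V)-\mathcal W_s(U,\emptyset)-\mathcal W_s(\emptyset,V)+\mathcal W_s(\emptyset,\emptyset).$$

**Proposition 4.2.** *We have $|\mathcal D_1-\mathcal D_0|\le C\alpha_N\gamma_N\,T^4(\varepsilon_N+\lambda)Z_0$.*

*Proof.* Add the elements of $U$ and of $V$ one at a time. This writes $\mathcal D_s$ as a sum of $|U||V|=\alpha_N\gamma_Np^2/4$ second differences $d_s$. In each of them, one index $\ell$ is added to a set $U'\subset U$ and one index $\ell'$ is added to a set $V'\subset V$. It suffices to show that
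$$|d_1-d_0|\le CT^4(\varepsilon_N+\lambda)Z_0/p^2.\tag{4.4}$$

Let $A'$ and $B'$ be the chords with sets $U'$ and $V'$. With $\delta_\ell$ as in (4.3), we obtain $d_s$ by inserting into $\mathcal W_s(\{A',B'\})$ the factor
$$\Big(\prod_{K\text{ crosses }A}(1-\delta_\ell(K))-1\Big)\Big(\prod_{K\text{ crosses }B}(1-\delta_{\ell'}(K))-1\Big).$$
Since $U$ and $V$ are disjoint, only background chords contribute.

Expand as in (4.1), and again use Lemma 2.1. A chord that supplies a factor to just one of the two products costs at most $\varrho$. A chord that supplies a factor to both costs at most $4\|\nu\|p^2/N^2\le T^2/N$. For $s\in\{0,1\}$, it follows that
$$d_s=\iint\mathbb E\big[\delta_\ell(K)\,\delta_{\ell'}(K')\,\mathcal W_s(\{A',B',K,K'\})\big]\,d\nu\,d\nu+O\Big(\frac{T^2}N+\frac{T^6}{p^3}\Big)Z_0,\tag{4.5}$$
where $K$ crosses $A$ and $K'$ crosses $B$. The remainder is within the bound (4.4).

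Fix the positions of $K$ and $K'$. Let $\mathcal W^\circ$ denote $\mathcal W_0(\{A',B',K,K'\})$ with all crossing weights among the four marked chords replaced by one. It is the same whether $K$ and $K'$ are diffuse or are sharp with $p$-element sets. By Lemma 2.1, $|\mathcal W^\circ|\le Z_0$.

For $s=0$, the weights among the marked chords are $1+O(\lambda)$. The expectation in (4.5) is then
$$(2p/N)^2\big(\mathcal W^\circ+O(\lambda Z_0)\big).$$

For $s=1$, the expectation is $(2p/N)^2$ times the mean of $\mathcal W_1(\{A',B',K,K'\})$, conditioned on the sets of $K$ and $K'$ containing $\ell$ and $\ell'$, respectively. Under this conditioning, $\mathbb E(\Omega-1)=O(\lambda)$. When $\Omega=1$, the four sets are disjoint and the weights among the marked chords equal one. By Proposition 4.1, the expectation is
$$(2p/N)^2\big(\mathcal W^\circ+O((\varepsilon_N+\lambda)Z_0)\big).$$
Integrating the difference over the positions gives a factor $\varrho^2\le T^4/p^2$, which proves (4.4). ∎

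### 4.3 Proof of the theorem

*Proof of Theorem 1.1.* Let $W$ be the signed numerator in (1.1), and let $\mathcal Z$ be the denominator. We first treat the ratio of expectations $\bar F_N=\mathbb EW/Z_1$. By Proposition 4.1 and Lemma 3.2, $\bar F_N(\tau)\to G_A^\alpha G_B^\gamma$.

The sum $\mathcal W_s(U,\emptyset)$ depends only on $\tau_1+\tau_2$, as the matrix representation in Lemma 2.1 shows. Similarly, $\mathcal W_s(\emptyset,V)$ depends only on $\tau_2+\tau_3$. Neither changes under $\tau\mapsto\tau+it\eta$, so $\mathcal W_s(U,V)$ and $\mathcal D_s$ have the same increments in $t$. Proposition 4.2, together with $Z_1/Z_0\to1$ and (3.5), now proves (1.2) for $\bar F_N$.

It remains to remove the expectation. By Duhamel's formula,
$$\frac{\partial W}{\partial J_I}=\pm(\lambda M)^{-1/2}\sum_j(\tau_j+it\eta_j)\int_0^1\mathrm{tr}(\psi_IO_{j,r})\,dr.$$
Here $O_{j,r}$ does not depend on $I$. It is a product of unitaries and of exponentials of $H$ whose lengths have nonnegative real parts summing to $\beta$. Bessel's and Hölder's inequalities give
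$$\sum_I|\mathrm{tr}(\psi_IO_{j,r})|^2\le\mathrm{tr}(O_{j,r}^*O_{j,r})\le\mathrm{tr}\,e^{-2\beta H}.$$
By Wick's formula, $\mathbb E\,\mathrm{tr}\,e^{-2\beta H}\le e^{2\beta^2/\lambda}$. The Gaussian Poincaré inequality therefore yields, for large $N$,
$$\operatorname{Var}W\le\frac{T^2e^{2\beta^2/\lambda}}{\lambda M}\le e^{-p/2},$$
since $M\ge2^p$ and $1/\lambda=o(p)$. The same bound holds for $\mathcal Z$.

We have $|W|\le\mathcal Z$, and $Z_1\ge1$ by Jensen's inequality. Hence
$$|F_N-\bar F_N|\le|W-\mathbb EW|+|\mathcal Z-Z_1|.$$
Take a grid of mesh $N^{-3}$ in $[0,t_*+R]$. By Chebyshev's inequality and the Borel–Cantelli lemma, almost surely $|F_N-\bar F_N|\le N^{-3}$ at all grid points for large $N$. Both functions are holomorphic and bounded by one on $\mathcal T$, so Cauchy's estimate makes them Lipschitz in $t$, uniformly in $N$. Thus $F_N-\bar F_N=O(N^{-3})$ on the whole interval.

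Since $\alpha_N\gamma_N\ge4/N$, this proves (1.2) and the convergence of $F_N(\tau)$. Formula (1.3) follows from these and (3.6). ∎

*Proof of Corollaries 1.2 and 1.3.* Write $\rho^{1/4}A(t)\rho^{1/4}=\sum_Ic_I\psi_I$. The coefficients are real, and they vanish unless $|I|$ and $|U|$ have the same parity. Therefore
$$F_N(\tau^\circ+it\eta)=\sum_Ic_I^2\,(-1)^{|I\cap V|}.\tag{4.6}$$
In particular, the correlator is real. The function $\Phi_{\alpha,\gamma}$ decreases strictly from $1$ to $0$ on $(0,\infty)$. The uniform convergence in (1.3), with $R$ sufficiently large, then gives Corollary 1.2.

For Corollary 1.3, take $t=t_*+s$ and fix $\gamma>0$. Put each index outside $U$ into $V$ independently with probability $\gamma p/(2N)$, so that $2|V|/p\to\gamma$ in probability. The correlator is bounded, and (1.3) holds along every deterministic sequence of sets with $2|V|/p\to\gamma$. We may therefore average (4.6) over $V$ and obtain
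$$\sum_Ic_I^2\Big(1-\frac{\gamma p}N\Big)^{|I\setminus U|}\longrightarrow(\kappa/2)^{\alpha+\gamma}\,\Phi_{\alpha,\gamma}(e^{\kappa s})$$
in probability. The proof that $F_N(\tau)$ converges also applies to $V=\emptyset$, and gives $\sum_Ic_I^2\to(\kappa/2)^\alpha$.

Since $p|U|/N\to0$, we may replace $(1-\gamma p/N)^{|I\setminus U|}$ by $e^{-\gamma p|I|/N}$, with an error that is $o(1)$ uniformly in $I$. Finally, if $Y'$ is an independent gamma variable of shape $\gamma$, then
$$\Phi_{\alpha,\gamma}(z)=\mathbb E\,e^{-zYY'}=\mathbb E\,(1+zY)^{-\gamma}.$$
Thus the Laplace transform of $p|I|/N$ converges in probability to that of $\log(2(1+e^{\kappa s}Y)/\kappa)$. ∎
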